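# Characterizing the Query Complexity of Approximate Nash Equilibria in General-sum Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** A game with $n$ players and $K$ actions per player has $nK^n$ payoffs. How many queries does a randomized learner need to find an approximate Nash equilibrium? At small constant accuracy, the best known lower bounds are $K^{2-o(1)}$ for two players and $2^{\Omega(n)}$ for two actions. We prove a lower bound of order $K^n/n^{13}$ for all $n,K\ge2$. It holds for well-supported equilibria at an absolute constant accuracy, and for ordinary approximate equilibria at accuracy of order $1/n$. For every fixed number of players, the query complexity is therefore $\Theta(K^n)$. The bound allows arbitrary linear queries with exact real answers. In particular, the first-order query complexity is $\Theta(K^{n-1})$, which is $\Theta(K)$ for bimatrix games. The proof starts from an idea that Hadiji, Sachs, van Erven and Koolen developed for zero-sum games: a change of payoffs orthogonal to the queries is invisible, as long as the payoffs have room to move. We extend this idea to randomized learners and apply it to a game whose only equilibrium lies at the end of a hidden path.

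## 1 Introduction

Finding a Nash equilibrium of an unknown game is a basic task in economics and multi-agent learning. The learner typically has access to a simulator, which returns the payoff at a pure profile, or the expected payoffs of all actions against a mixed profile. Reading the entire game is always possible. This leads to the following question:

> *Can a randomized learner find an approximate Nash equilibrium with substantially fewer queries than it takes to read the game?*

For zero-sum games and for correlated equilibria, the answer is yes at every constant accuracy. For Nash equilibria of general-sum games the question has been studied since [3, 8, 9], but the lower bounds at constant accuracy have stayed below the size of the game. We show that the answer is no.

### 1.1 Contributions

**Lower bounds.** We show that $\Omega(K^n/n^{13})$ linear queries are necessary to find a $5\cdot10^{-6}$-well-supported equilibrium or a $(10^{-12}/n)$-Nash equilibrium (Theorem 9 in Section 4). The learner may be adaptive, randomized and computationally unbounded. Table 1 compares some consequences with the best earlier bounds we know of.

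| Setting | Earlier lower bound | Theorem 9 | Upper bound |
|---|---|---|---|
| 2 players, payoff queries | $K^{2-o(1)}$ [11] | $\Omega(K^2)$ | $2K^2$ |
| 2 players, first-order queries | $K^{1-o(1)}$, rounded answers [11] | $\Omega(K)$, exact answers | $K$ |
| 3 players, payoff queries | $K^{2-o(1)}$ [11] | $\Omega(K^3)$ | $3K^3$ |
| 2 actions, well-supported, payoff queries | $2^{\Omega(n)}$ [3] | $\Omega(2^n/n^{13})$ | $n2^n$ |

*Table 1: Randomized query complexity at small constant accuracy.*

**Upper bounds.** The accuracy $1/n$ is optimal up to a logarithmic factor. For fixed $n$ and $\varepsilon\ge8\ln(n)/n$, an $\varepsilon$-Nash equilibrium can be found with $O(K^{n-1}\log K)$ payoff queries (Proposition 2 in Section 3).

### 1.2 Related Work on Lower Bounds

Earlier arguments stop short of the size of the game for one or more of three reasons.

- They require a deterministic learner, or an accuracy that vanishes with $K$.
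- They encode a fixed-point problem in the actions, and the encoding has a superconstant overhead.
- They use payoffs from a finite alphabet. With exact answers, a single query identifies such a game [12].

**Two Players.** Fearnley, Gairing, Goldberg and Savani [8] began the study of payoff queries in bimatrix games. Fearnley and Savani [9] proved quadratic lower bounds for deterministic learners at constant accuracy, and for randomized learners at accuracy of order $1/K$. Göös and Rubinstein [11] proved that constant accuracy requires $K^{2-o(1)}$ bits of randomized communication. The query bounds attributed to them in Table 1 follow by simulation.

**Many Players.** For binary actions, Babichenko [3] proved a bound of $2^{\Omega(n)}$ for well-supported equilibria. Chen, Cheng and Tang [4] obtained $2^{\Omega(n/\log n)}$ for ordinary approximate equilibria, and Rubinstein [21] improved this to $2^{\Omega(n)}$. These results do not determine the constant in the exponent.

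**Techniques We Build On.** Our starting point is the work of Hadiji, Sachs, van Erven and Koolen [12] on zero-sum games. Their adversary moves the matrix in directions orthogonal to past queries, while keeping it away from the boundary of the cube of admissible payoffs. We replace this adversary by a fixed distribution on a cube, and charge each direction according to the room left in each coordinate. The resulting inequality resembles the adaptive sensing bounds of [2], which concern Gaussian noise.

Several other ingredients have precedents. Hiding the end of a random walk goes back to [1, 13]. The backward flow in our game plays the same role as in the fixed-point construction of [14]. Comparing a path with a shorter path plus a cycle comes from critical block sensitivity arguments [10, 11]. Our use of two alternative witnesses is close in spirit to [15].

**Other Related Work.** Zero-sum games need only $O(\log(K)/\varepsilon)$ first-order queries [20]; see [16, 17, 22] for sharper upper and lower bounds in $\varepsilon$. Correlated equilibria need only $\mathrm{polylog}(K)$ first-order queries at constant accuracy [5, 18].

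## 2 Setting and Notation

**General Notation.** A game is a vector $U\in\mathbb R^D$, with $D=nK^n$, which lists the payoff of every player at every pure profile. Players maximize. Given a mixed profile $x$, the *gap* of action $b$ of player $i$ is
$$\max_{b'}U_i(b',x_{-i})-U_i(b,x_{-i}).$$
The profile is an *$\varepsilon$-Nash equilibrium* if each player's average gap under $x_i$ is at most $\varepsilon$. It is *$\varepsilon$-well-supported* if every action played with positive probability has gap at most $\varepsilon$. We write $\mathrm{TV}$ for total variation distance.

**Query Models and Objectives.** We consider three kinds of query, all answered exactly.

- A *payoff query* returns one coordinate of $U$.
- A *first-order query* at $x$ returns $U_i(b,x_{-i})$ for all $i$ and $b$.
- A *linear query* returns $\langle q,U\rangle$ for a vector $q\in\mathbb R^D$ of the learner's choice.

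A payoff query is a linear query, and a first-order query amounts to $nK$ linear queries. The learner chooses its queries and its output as measurable functions of a random seed and the earlier answers. It must succeed with probability at least $2/3$ on every $U\in[-1,1]^D$. We count queries in the worst case.

## 3 Upper Bounds

We first record the cost of reading the game.

**Proposition 1.** *The game can be recovered with $nK^n$ payoff queries, or with $K^{n-1}$ first-order queries.*

For the second claim, query the pure profiles whose actions sum to $0$ modulo $K$. Every pure profile of $n-1$ players extends to one of these.

With many players, an ordinary approximate equilibrium can be found faster, because each player can afford to play at random with small probability.

**Proposition 2.** *Let $\varepsilon\in(0,1]$, and let the integer $r\ge1$ satisfy $\mathbb P[\mathrm{Bin}(n-1,\varepsilon/4)<r]\le\varepsilon/8$. Then an $\varepsilon$-Nash equilibrium can be found with*
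$$O\Big(\varepsilon^{-2}n^2\tbinom nr K^{n-r}\log K\Big)$$
*payoff queries. The choice $r=1$ is allowed whenever $\varepsilon\ge8\ln(n)/n$.*

The proof is in Appendix A.

## 4 A Tight Lower Bound on the Query Complexity of Approximate Equilibria

### 4.1 Overview and Notation

The proof has three ingredients.

- We build a game whose only approximate equilibrium is the end of a path.
- We add a small continuous mask to the payoffs, and show that the learner cannot notice a change that is nearly orthogonal to its queries.
- We draw two paths with different ends, and link them by changes of this kind.

Detailed proofs are in Appendices B–D. We fix the constants
$$\kappa=10^{-3},\qquad \eta=\kappa/10,\qquad \lambda=\eta/3,\qquad \delta=\eta/4,\qquad \sigma=\varepsilon_0=\delta/5=5\cdot10^{-6}.$$
Throughout, $K^n\ge N_0$ for a sufficiently large absolute constant $N_0$. In particular, $K\ge4$ if $n\le3$.

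### 4.2 Proof

#### Step I: Equilibria Are at the End of the Track

Each player $i$ chooses a *position* $a_i\in A_i=\{0,\dots,K_i-1\}$. Players $n-1$ and $n$ also choose a *sign* in $\{-1,+1\}$. Accordingly, $K_i=\lfloor K/2\rfloor$ for these two players and $K_i=K$ for the others. Position $0$ of player 1 or player 2 is called an *exit*. Two points of $A_1\times\dots\times A_n$ are *neighbours along axis $i$* if they differ exactly in coordinate $i$.

**Definition 3.** A *track* is a set $S$ of points, with an orientation of its full neighbour graph, such that:

- the graph is the disjoint union of a directed path $s\to s^+\to\cdots$ and at most one directed cycle, which has length at least five;
- $s=(s_1,0,\dots,0)$ with $s_1\ne0$, and every other point of $S$ has $a_1\neq0$ and $a_2\ne0$.

The last point of the path is the *end*. The *label* $\iota(a)$ is the axis of the edge entering $a$, with $\iota(s)=1$.

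The edge $s\to s^+$ is along axis 2, and the graph has no triangle. Hence every edge along axis $i$ has a head with label $i$ and a tail with a different label.

We now define the game $\theta_S$. Player $n$ *reads* the sign of player $n-1$, and all other players read the sign of player $n$. A player $i$ who reads the sign $d$ receives the position payoff
$$
v_i(a,d)=\begin{cases}1-\kappa&\text{if $a_i$ is an exit,}\\[2pt]
\mathbf 1\{a\in S\}\big(1+\eta\, d\,\mathbf 1\{\iota(a)=i\}\big)+\lambda\mathbf 1\{a_i=0\}&\text{otherwise.}\end{cases}\tag{1}
$$
A player who chooses the sign $d'$ receives in addition
$$d'\big(\kappa/4-\mathbf 1\{a_j=0\}\big).\tag{2}$$
Here $j=1$, unless the player in question is player 1, in which case $j=2$.

If $K$ is odd, players $n-1$ and $n$ each have one spare action. At a profile containing a spare action, those who use one receive $-2$ and all others receive $0$.

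The reward for lying in $S$ holds the players on the track, and the term in $\eta$ pushes them along it. The exits rule out spread-out profiles. They also create new candidate equilibria, in which players 1 and 2 exit with probability about $\kappa$. The signs detect this situation and reverse the push, so these candidates are driven back to the start, where they cannot survive.

**Lemma 4.** *In every $\delta$-well-supported equilibrium of $\theta_S$, the positions equal the end of $S$ with probability one.*

**Corollary 5.** *Let $z\in[-1,1]^D$ and $U=(\theta_S+\sigma z)/3$. Then $U\in[-1,1]^D$. Every $\varepsilon_0$-well-supported equilibrium of $U$, and every $(10^{-12}/n)$-Nash equilibrium of $U$, gives probability more than $1/2$ to the end of $S$.*

#### Step II: Changes Far from the Span of the Queries Are Invisible

Fix a deterministic learner making $T\le D$ linear queries. Extend it arbitrarily to answers that no bounded game produces. Let the mask $Z\in[-1,1]^D$ have independent coordinates with density
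$$\varphi(z)=\tfrac{315}{256}(1-z^2)^4,\qquad |z|\le1 .$$
For $\theta\in\mathbb R^D$, let $P_\theta$ be the law of the answers on the input $(\theta+\sigma Z)/3$.

**Lemma 6.** *For every $\theta\in\mathbb R^D$ there is a positive semidefinite matrix $Q_\theta$ with $\operatorname{Tr}Q_\theta\le16\sigma^{-2}\sqrt{TD}$ such that, for all $h\in\mathbb R^D$,*
$$\mathrm{TV}(P_\theta,P_{\theta+h})\le2\|h\|_\theta,\qquad\text{where }\|h\|_\theta^2=h^\top Q_\theta h .$$

A bounded mask is needed for a tight result. A Gaussian mask would need variance $O(1/\log D)$ to keep all its coordinates small, and we would lose a logarithmic factor.

Lemma 6 shows that a piece of track *added* in an unpredictable place goes unnoticed. We also need to *remove* a piece. This is harder, since the track is sparse and the learner may concentrate on it. The next statement shows that a piece $e$ can be removed if it has a substitute $e'$, and each is hard to notice in the presence of the other.

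**Corollary 7.** *For all $\theta^0,e,e'\in\mathbb R^D$,*
$$\mathrm{TV}(P_{\theta^0+e},P_{\theta^0})\le4\|e'\|_{\theta^0+e}+4\|e\|_{\theta^0+e'} .$$

#### Step III: Construction of the Tracks

We draw a long random path and cut out a short piece. We can then either fill the gap, or close the second part of the path into a cycle. The two repairs give different ends, and each can be carried out in many ways.

**Lemma 8.** *There are an absolute constant $C$, finitely supported random vectors $\theta^0,e_1,e_1',e_2,e_2'$, and an event $\mathcal V$ of probability at least $0.96$, with the following properties.*

*(a) On $\mathcal V$, the vectors $\theta^0+e_1$ and $\theta^0+e_2$ are the games of two tracks with different ends.*

*(b) For any family $(Q_\theta)$ of positive semidefinite matrices of trace at most $W$, and for $j=1,2$,*
$$\mathbb E\big[\mathbf 1_{\mathcal V}\|e_j'\|^2_{\theta^0+e_j}\big]\le\frac{Cn^6W}{K^n}\qquad\text{and}\qquad\mathbb E\big[\mathbf 1_{\mathcal V}\|e_j\|^2_{\theta^0+e'_j}\big]\le\frac{Cn^6W}{K^n}.$$

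#### Step IV: Conclusion

**Theorem 9.** *There are absolute constants $c,N_0>0$ such that the following holds for all $n,K\ge2$ with $K^n\ge N_0$. Any randomized learner that finds a $5\cdot10^{-6}$-well-supported equilibrium, or a $(10^{-12}/n)$-Nash equilibrium, needs*
$$T\ge c\,K^n/n^{13}$$
*linear queries, and hence at least $c\,K^{n-1}/n^{14}$ first-order queries.*

*Proof.* We may assume $T\le D$. Draw the vectors of Lemma 8 independently of the learner's seed, and define $P_\theta$ and $Q_\theta$ separately for each seed.

On $\mathcal V$, Corollary 5 shows that no output is correct both for a masked version of $\theta^0+e_1$ and for a masked version of $\theta^0+e_2$. The learner succeeds on each with probability at least $2/3$. So, on $\mathcal V$, the average over the seed of $\mathrm{TV}(P_{\theta^0+e_1},P_{\theta^0+e_2})$ is at least $1/3$.

Compare both laws with $P_{\theta^0}$ using Corollary 7. Then apply Jensen's inequality and Lemma 8(b) to the four resulting terms, with $W=16\sigma^{-2}\sqrt{TnK^n}$. This gives
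$$\frac{0.96}{3}\le\mathbb E\big[\mathbf 1_{\mathcal V}\,\mathrm{TV}(P_{\theta^0+e_1},P_{\theta^0+e_2})\big]\le16\sqrt{\frac{Cn^6W}{K^n}} .$$
Thus $\sqrt{TnK^n}\ge c'K^n/n^6$ for an absolute constant $c'>0$, which is the claim. ∎

Together with Proposition 1, this settles the case of a fixed number of players.

**Corollary 10.** *Fix $n\ge2$ and $0\le\varepsilon\le10^{-12}/n$. The randomized query complexity of $\varepsilon$-Nash equilibria is $\Theta(K^n)$ for payoff queries and for linear queries, and $\Theta(K^{n-1})$ for first-order queries.*

### 4.3 Potential Improvements and Discussion

We have not optimized the constants or the power of $n$. A more substantial gap remains for ordinary approximate equilibria when $\varepsilon$ is fixed and $n$ grows. For large $K$, Proposition 2 lowers the exponent of $K$ to $(1-\Omega(\varepsilon))n$, and we do not know whether this is optimal. Our track does not tolerate errors by a constant fraction of the players, so a matching lower bound would probably need error correction.

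## 5 Discussion: Future Work and Conclusion

At small constant accuracy and with a fixed number of players, finding a Nash equilibrium costs a constant fraction of the queries needed to read the game. Randomization and exact linear measurements do not change this. Since Lemma 6 and Corollary 7 do not refer to games, they may be useful for other search problems that tolerate small entrywise perturbations.

**Limitations.** Our accuracy constants are far below those achieved by known algorithms with nearly linearly many queries [9]. Theorem 9 also concerns queries only, and does not improve the communication bound of [11].

## A Details for Upper Bounds

**Proof of Proposition 2.** Let $\tau=\varepsilon/4$. Define $\tilde U_i(a)$ as the expected payoff of player $i$ when each *other* action in $a$ is independently replaced by a uniform one with probability $\tau$.

The terms with fewer than $r$ replacements contribute at most $\varepsilon/8$ in absolute value, and we drop them. Each remaining term is an average of means of $U_i$ over subcubes with exactly $r$ free coordinates. There are at most $n\binom nrK^{n-r}$ such means. By Hoeffding's inequality, $O(\varepsilon^{-2}n\log K)$ samples of each estimate all of them within $\varepsilon/8$, with probability at least $2/3$.

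We thus know a game within $\varepsilon/4$ of $\tilde U$ in every entry. An exact equilibrium $x$ of this game is an $(\varepsilon/2)$-Nash equilibrium of $\tilde U$. Output $\tilde x_i=(1-\tau)x_i+\tau\,\mathrm{Unif}$. Since $U_i(b,\tilde x_{-i})=\tilde U_i(b,x_{-i})$, each average gap is at most $\varepsilon/2+2\tau=\varepsilon$.

Finally, if $1\ge\varepsilon\ge8\ln(n)/n$, then $(1-\tau)^{n-1}\le e^{-\varepsilon n/8}\le1/n\le\varepsilon/8$. ∎

## B Proofs of Lemma 4 and Corollary 5

**Proof of Lemma 4.** Spare actions have gap at least $1$, so they are not played. Let $\mu=\mu_1\otimes\dots\otimes\mu_n$ be the law of the positions. Put
$$p_j=\mu_j(0)\quad(j=1,2),\qquad r_i(b)=\mathbb P_{a\sim\mu}[(b,a_{-i})\in S].$$
Let $V_i(b)$ be the expectation of (1) when player $i$ takes position $b$. If $b$ is not an exit, then
$$(1-\eta)r_i(b)\le V_i(b)-\lambda\mathbf 1\{b=0\}\le(1+\eta)r_i(b).$$
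Payoff (1) does not depend on the player's own sign, and payoff (2) does not depend on the player's own position. So every supported position is $\delta$-optimal for $V_i$, and every supported sign is $\delta$-optimal for (2).

*Part 1: nobody always exits.* Suppose $p_2=1$. The only point of $S$ with $a_2=0$ is $s$. So for $i\ge3$ we have $V_i(b)=0$ when $b\ne0$, while $V_i(0)\ge\lambda>\delta$. All these players therefore take position $0$. Then $V_1(s_1)\ge1-\eta>1-\kappa+\delta$, and player 1 takes $s_1$ with probability one. Now $V_2(s_2^+)\ge1-\eta$, which contradicts $p_2=1$.

Hence $p_2<1$. Also $p_1<1$, because $p_1=1$ would give $r_2\equiv0$ and so $p_2=1$.

*Part 2: the support is small.* Let $G_i$ be the support of $\mu_i$ with any exit removed, and let $G=\prod_iG_i$. By Part 1, $G$ is nonempty. For $j\le2$ and $b\in G_j$, comparison with the exit gives $r_j(b)\ge1-\kappa-2\eta$. Since $r_2(b)\le1-p_1$, we get
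$$\mu(S)=\sum_{b\in G_1}\mu_1(b)r_1(b)\ge(1-\kappa-2\eta)^2\ge1-2\kappa-4\eta.$$
For $i\ge3$, some position has $r_i\ge\mu(S)$, so every $b\in G_i$ has $r_i(b)\ge\mu(S)-2\eta-\lambda-\delta$. In all cases,
$$\mu(S)\ge1-3\kappa\qquad\text{and}\qquad r_i(b)\ge1-3\kappa\quad(b\in G_i).$$

Take any $m$ pairs $(i,b)$ with $b\in G_i$. By a union bound, with probability at least $1-3\kappa(m+1)$ the point $a\sim\mu$ and all $m$ points $(b,a_{-i})$ lie in $S$. If some $G_i$ had three elements, $S$ would therefore contain a triangle. If three of the $G_i$ had two elements, some point of $S$ would have three neighbours. So $G$ is a point, an edge or a $2\times2$ square.

Call $a\in S\cap\operatorname{supp}\mu$ a *hub* if $(b,a_{-i})\in S$ for all $i$ and all $b\in G_i$. This condition is automatic when $i\ne2$ and $|G_i|=1$, so at most five pairs matter. Hence
$$\mu(\text{hubs})\ge1-18\kappa.\tag{3}$$

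We also record that
$$G=\{s^+\}\quad\Longrightarrow\quad p_1=p_2=0.\tag{4}$$
Indeed, in this case $r_1(s_1)=1$, which forces $p_1=0$. Then $r_2(s_2^+)=1$, which forces $p_2=0$.

The only neighbour of $s$ in $S$ is $s^+$. If $s$ were a hub, we would have $G=\{s^+\}$ and $p_2>0$, contrary to (4). So all hubs lie in $G$, and $p_2\le18\kappa$ by (3).

It follows that $G\cap S$ is a directed path with one, two or three points. If $G$ is a square, exactly one corner is missing from $S$, because $S$ has no 4-cycle. The opposite corner is then the only hub. The measure $\mu'=\mu(\cdot\mid G)$ is a product, so by (3) it gives the missing corner mass at most $(18\kappa)^2\le\kappa/3$. In every case, $\mu'(S)\ge1-\kappa/3$.

*Part 3: the signs are pure and equal.* Let $\{j,j'\}=\{1,2\}$ and suppose $p_j>0$. Then $r_j(b)\le1-\kappa+\delta+\eta$ for all $b\in G_j$. On the other hand,
$$\sum_b\mu_j'(b)r_j(b)\ge(1-p_{j'})\,\mu'(S)\ge1-p_{j'}-\kappa/3.$$
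So $p_{j'}\ge2\kappa/3-\eta-\delta\ge\kappa/2$. Exchanging the roles of $j$ and $j'$ gives $p_j\ge\kappa/2$. By (2), only two cases remain:

- $p_1=p_2=0$, and both signs are $+1$;
- $p_1,p_2\ge\kappa/2$, and both signs are $-1$.

*Part 4: positive signs.* Here $\operatorname{supp}\mu=G$. Suppose $G$ does not consist of the end alone. If $G\cap S$ has an edge, let $u\to u'$ be its first edge. Otherwise let $G=\{u\}$ and let $u'$ be the successor of $u$.

Let $i$ be the axis of this edge, and put $\omega=\mu_{-i}(u_{-i})$. Every hub agrees with $u$ outside coordinate $i$, so $\omega\ge1-18\kappa$. The only point of $G\cap S$ with $i$-th coordinate $u_i$ is $u$. Moreover $\iota(u)\ne i=\iota(u')$, and $u'_i$ is not an exit. Therefore
$$V_i(u_i')-V_i(u_i)\ge\omega\eta-\lambda>\delta.\tag{5}$$
This is impossible, since $u_i$ is supported.

*Part 5: negative signs.* If $G\cap S$ has an edge, let $u'\to u$ be its last edge. Otherwise let $G=\{u\}$ and let $u'$ be the predecessor of $u$. By (4), $u'\ne s$. Define $i$ and $\omega$ as before; again $\omega\ge1-18\kappa$.

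The point $u'$ contributes $\omega$ to $V_i(u_i')$, and $u$ contributes $(1-\eta)\omega$ to $V_i(u_i)$. Since $S\cap\operatorname{supp}\mu\subseteq(G\cap S)\cup\{s\}$, the only other point of $S$ that can contribute to $V_i(u_i)$ is $s$. If it does not, then (5) holds again.

Suppose it does. Then $s\in\operatorname{supp}\mu$ and $s_i=u_i$, so $i\ne2$. Let $\tilde s\in G$ be the point $s$ with its second coordinate replaced by $u_2$. We have $\tilde s\neq u$, since otherwise $u=s^+$ and $u'=s$. As $\tilde s$ and $u$ agree in coordinates $i$ and $2$, the set $G$ is a square, $G_2=\{u_2\}$, and $\tilde s$ is the missing corner.

The point $(u_i',\tilde s_{-i})$ is then the first point of $G\cap S$. It adds to $V_i(u_i')$ at least
$$(1-\eta)\mu_{-i}(\tilde s_{-i})=(1-\eta)\frac{1-p_2}{p_2}\,\mu_{-i}(s_{-i})\ge(1+\eta)\mu_{-i}(s_{-i}),$$
which is at least what $s$ adds to $V_i(u_i)$. So (5) still holds, and negative signs are impossible. ∎

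**Proof of Corollary 5.** The entries of $\theta_S$ lie in $[-2,2.01]$, so $U\in[-1,1]^D$. An $\varepsilon_0$-well-supported equilibrium of $U$ is $(3\varepsilon_0+2\sigma)$-well-supported in $\theta_S$. Since $3\varepsilon_0+2\sigma=\delta$, Lemma 4 applies.

For an $\varepsilon$-Nash equilibrium with $\varepsilon=10^{-12}/n\le\varepsilon_0^2/(16n)$, we use the standard trimming argument of [6]. Delete all actions with gap above $\varepsilon_0/2$ and renormalize. By Markov's inequality, the joint law moves by at most $2n\varepsilon/\varepsilon_0\le\varepsilon_0/8$ in total variation. Each gap thus changes by at most $\varepsilon_0/2$, and the new profile is $\varepsilon_0$-well-supported. So the original profile gives the end probability at least $1-\varepsilon_0/8$. ∎

## C Proofs of Lemma 6 and Corollary 7

By rescaling, assume that the input is $\theta+Z$. This accounts for the factor $\sigma^{-2}$ in the trace. By Gram–Schmidt and padding, assume that the learner makes exactly $T$ orthonormal queries.

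For a sequence of answers $y\in\mathbb R^T$, let $\Pi=\Pi(y)$ be the orthogonal projection onto the span of the queries. Let $\mathcal E(y)$ be the set of candidate inputs, that is, those producing $y$. It is an affine space parallel to $\ker\Pi$.

Each query slices the current candidate space into parallel hyperplanes. So $T$ applications of Fubini's theorem give
$$\int_{\mathbb R^D}F=\int_{\mathbb R^T}\Big(\int_{\mathcal E(y)}F\Big)\,dy\qquad\text{for measurable }F\ge0 .$$
With $f=\varphi^{\otimes D}$, the law $P_\theta$ therefore has density
$$p_\theta(y)=\int_{\mathcal E(y)}f(w-\theta)\,dw.\tag{6}$$

**Proof of Lemma 6.** Define
$$Q_\theta=4\,\mathbb E\big[\Pi\,\operatorname{diag}\big((1-|Z_j|)^{-2}\big)\,\Pi\big],$$
where the learner is run on $\theta+Z$. We have $\sum_j\Pi_{jj}^2\le\operatorname{Tr}\Pi=T$ and $\mathbb E(1-|Z_j|)^{-4}=\frac{315}{256}\cdot\frac{62}{5}\le16$. By Cauchy–Schwarz,
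$$\operatorname{Tr}Q_\theta=4\,\mathbb E\sum_j\frac{\Pi_{jj}}{(1-|Z_j|)^2}\le16\sqrt{TD}.$$

For scalars with $|z|<1$ and $|v|\le1-|z|$,
$$\frac{\sqrt{\varphi(z+v)\varphi(z-v)}}{\varphi(z)}=\Big(1-\frac{v^2}{(1-z)^2}\Big)^2\Big(1-\frac{v^2}{(1+z)^2}\Big)^2\ge1-\frac{4v^2}{(1-|z|)^2}.$$
For larger $|v|$ the last expression is negative, so it remains a lower bound. Multiplying over coordinates gives, for $z\in(-1,1)^D$ and $v\in\mathbb R^D$,
$$\sqrt{f(z+v)f(z-v)}\ge f(z)\Big(1-4\sum_j\frac{v_j^2}{(1-|z_j|)^2}\Big).\tag{7}$$

Now comes the idea taken from [12]. The vector $h-\Pi h$ is orthogonal to all queries, so translating by it preserves $\mathcal E(y)$. In formula (6) for $p_{\theta\pm h}(y)$, we may therefore replace $h$ by $\Pi h$. Cauchy–Schwarz on $\mathcal E(y)$ gives
$$g(y):=\sqrt{p_{\theta+h}(y)\,p_{\theta-h}(y)}\ge\int_{\mathcal E(y)}\sqrt{f(w-\theta-\Pi h)\,f(w-\theta+\Pi h)}\,dw.$$
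Apply (7) with $v=\Pi h$ and integrate over $y$. With $\chi=\|h\|_\theta^2$, we obtain $\int(p_\theta-g)_+\le\chi$.

We may assume $\chi\le1$. Then $\int g\ge1-\chi$, so Le Cam's inequality gives
$$\mathrm{TV}(P_{\theta+h},P_{\theta-h})\le\Big(1-\big(\textstyle\int g\big)^2\Big)^{1/2}\le\sqrt{2\chi}.$$
Since $g\le(p_{\theta+h}+p_{\theta-h})/2$, we conclude that
$$\mathrm{TV}(P_\theta,P_{\theta+h})\le\int(p_\theta-g)_++\int(g-p_{\theta+h})_+\le\chi+\tfrac12\sqrt{2\chi}\le2\sqrt\chi.\qquad∎$$

**Proof of Corollary 7.** Put $\theta=\theta^0+e$ and $\theta'=\theta^0+e'$. Let $\alpha=2\|e'\|_\theta$ and $\alpha'=2\|e\|_{\theta'}$. Lemma 6 gives $\mathrm{TV}(P_\theta,P_{\theta-e'})\le\alpha$. Applied along the chain
$$\theta,\qquad\theta+e'=\theta'+e,\qquad\theta',\qquad\theta'-e,$$
it also gives $\mathrm{TV}(P_\theta,P_{\theta'-e})\le\alpha+2\alpha'$.

The density $f$ is log-concave, and marginals of log-concave functions are log-concave [19]. By (6), the map $\vartheta\mapsto p_\vartheta(y)$ is thus log-concave for each $y$. The midpoint of $\theta-e'$ and $\theta'-e$ is $\theta^0$, so $p_{\theta^0}\ge\min(p_{\theta-e'},p_{\theta'-e})$. Hence
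$$\int(p_\theta-p_{\theta^0})_+\le\int(p_\theta-p_{\theta-e'})_++\int(p_\theta-p_{\theta'-e})_+\le2\alpha+2\alpha'.\qquad∎$$

## D Proof of Lemma 8

Let $B_i$ be $A_i$ with any exit removed, and put $B=\prod_iB_i$ and $N=|B|$. Every $B_i$ has at least $K/5$ elements, and at most four of them have fewer than $K$. So $N\ge K^n/625$. Set
$$\ell=\Big\lfloor\frac{N}{800\,n^3K}\Big\rfloor .$$
Since $K^{n-1}\ge\sqrt{K^n}$ and $n\le\log_2K^n$, a large enough $N_0$ ensures $\ell\ge5$. In particular, $\ell K=\Omega(K^n/n^3)$.

**Two walks.** The *leg* from a point $X$ to a point $Y$ consists of $n$ steps, and step $i$ visits $(Y_1,\dots,Y_i,X_{i+1},\dots,X_n)$. A step that changes the current point is a *move*.

Let the *waypoints* $X^1,\dots,X^{2\ell}$ be independent and uniform on $B$, and fix $k\in\{1,\dots,\ell\}$.

- Walk 1 follows the legs $0\to X^1\to\dots\to X^{2\ell}$.
- Walk 2 has an open component $0\to X^1\to\dots\to X^k$ and a closed component $X^{k+1}\to\dots\to X^{2\ell}\to X^{k+1}$.

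Two steps of a walk are *far* if they lie on different components, or are at least $n$ steps apart on the same component (in both directions, if it is closed). A *collision* is the event that two given far steps visit points at Hamming distance at most one. A walk is *valid* if it has no collision.

A valid walk traces a track. Indeed, between two steps that are not far, each coordinate is updated at most once. The distance between their points is therefore the number of moves between them. So distinct moves visit distinct points, and only consecutive moves visit neighbours. The closed component contains at least $\ell\ge5$ distinct waypoints. The condition on $s$ holds because $0\notin B_1\cup B_2$. The end is $X^{2\ell}$ for Walk 1 and $X^k$ for Walk 2, and these differ when Walk 1 is valid.

**Avoiding collisions.** We use the Lovász Local Lemma [7] in the following standard form. Suppose that each event in a finite family has probability at most $p$, and is independent of the collection of all but at most $\Delta\ge1$ of the others. If $4p\Delta\le1$, then all the events can be avoided with positive probability. Moreover, each has probability at most $2p$ conditionally on avoiding any set of the others.

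Far steps use disjoint sets of waypoint coordinates, so their points are independent. At least one of the two is uniform on $B$. Each collision thus has probability at most $p=nK/N$. A waypoint affects at most $2n$ of the $2n\ell$ steps, hence at most $4n^2\ell$ collisions. A collision involves at most four waypoints. We can therefore take $\Delta=16n^2\ell$, and $4p\Delta\le1$.

The collisions that do not involve $X^{k+1}$ are the same events for both walks. Call them the *core collisions*. Conditionally on avoiding them, each walk is invalid with probability at most $4n^2\ell\cdot2p\le0.01$.

Our probability space is as follows. Draw $k$ uniformly, then draw the waypoints conditionally on having no core collision. Draw a further independent uniform point $Y\in B$. Walks $1'$ and $2'$ are Walks 1 and 2 with $Y$ in place of $X^{k+1}$. Given everything else, $X^{k+1}$ and $Y$ are independent and uniform, hence exchangeable. Let $\mathcal V$ be the event that all four walks are valid. Then $\mathbb P(\mathcal V)\ge0.96$.

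**The vectors.** By (1),
$$\theta_S=\theta_\varnothing+\sum_{a\in S}E(a,\iota(a)),$$
where $\theta_\varnothing$ does not depend on $S$. The vector $E(a,i)$ has entries in $[0,1+\eta]$ and is supported on the $4n$ payoffs at profiles with positions $a$. To any walk, valid or not, associate $\theta_\varnothing$ plus one term $E(a,i)$ for each move to a point $a$ along an axis $i$.

Let $\theta^0$ be the sum of $\theta_\varnothing$, the terms of all legs not incident to $X^{k+1}$, and $E(X^{k+2},n)$. This vector is the same for all four walks. Define $e_1,e_1',e_2,e_2'$ by subtracting $\theta^0$ from the vectors of the four walks. Property (a) follows.

Consider the two legs $X^-\to Y\to X^+$ of Walk $j'$, where $X^+=X^{k+2}$. If their final step is a move, its term cancels $E(X^+,n)$. If it is not, then $X^+$ is also the point visited by the previous step. Thus $e_j'$ is supported on the set $J$ of payoffs at the $2n-1$ points
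$$
\begin{aligned}
&(Y_1,\dots,Y_i,X^-_{i+1},\dots,X^-_n),&&1\le i\le n,\\
&(X^+_1,\dots,X^+_i,Y_{i+1},\dots,Y_n),&&1\le i<n.
\end{aligned}\tag{8}
$$
We have $|J|\le8n^2$ and $\|e_j'\|_\infty\le3$. So for every positive semidefinite $Q$,
$$e_j'^{\top}Qe_j'\le9\Big(\sum_{m\in J}\sqrt{Q_{mm}}\Big)^2\le72n^2\sum_{m\in J}Q_{mm}.\tag{9}$$

**The substitute is unpredictable.** By exchangeability, it suffices to prove the first inequality in (b). A valid walk has no core collision. We therefore only increase the expectation if, for each $k$, we drop $\mathbf 1_{\mathcal V}$ and condition the independent waypoints on Walk $j$ being valid.

For $j=1$, the conditioned walk is independent of $k$. For $j=2$ and fixed $k$, rotating the waypoints of the closed component preserves both their law and the game. In either case, we may fix a valid walk, and with it the matrix $Q=Q_{\theta^0+e_j}$, and average over which waypoint is replaced. Each of $X^-$ and $X^+$ is then uniform on a set of at least $\ell$ waypoints, and $Y$ is independent of them.

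Distinct waypoints of a valid walk are at distance at least two. Those that share coordinates $i+1,\dots,n$ must therefore differ somewhere in coordinates $2,\dots,i$. So the $i$-th point in the first row of (8) takes any given value with probability at most
$$\frac{|B_2|\cdots|B_i|}{\ell}\cdot\frac1{|B_1|\cdots|B_i|}=\frac1{\ell|B_1|}\le\frac5{\ell K}.$$
The same argument with the coordinates reversed gives the bound $1/(\ell|B_n|)\le5/(\ell K)$ for the second row. Hence $\mathbb P(m\in J)\le10n/(\ell K)$ for every payoff index $m$. By (9),
$$\mathbb E\big[\mathbf 1_{\mathcal V}\|e_j'\|^2_{\theta^0+e_j}\big]\le\frac{720\,n^3W}{\ell K}\le\frac{Cn^6W}{K^n}.\qquad∎$$
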